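\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\nn}{\mathfrak n}
\newcommand{\NN}{\mathcal N}

\begin{document}

\title[Spectrum in algebraic varieties]{Moment inequalities without curvature for lattice points on algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{(0). Summary}

We study trigonometric polynomials
\[
f(x)=\sum_{\xi\in X}a_\xi e^{2\pi i x\cdot\xi},\qquad x\in\T^n, \tag{0.1}
\]
whose frequencies lie in $B_N=\Z^n\cap[-N,N]^n$ and on a surface of dimension $m\ge1$. For dilates of a hypersurface with positive definite second fundamental form, Bourgain \cite{B} proved
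\[
\|f\|_p\ll_\varepsilon N^\varepsilon\|f\|_2 \tag{0.2}
\]
when $p\le 2+\frac2m$. The decoupling theorem of Bourgain and Demeter \cite{BD1} extends this to $p\le2+\frac4m$, a range that is optimal for the paraboloid. We show that on algebraic varieties the full range is available without any curvature hypothesis. The only obstruction comes from linear subspaces.

Let $V\subset\C^n$ be an algebraic set of dimension at most $m$ and degree at most $D$. Its coefficients, singularities and codimension are arbitrary. Call a rational linear subspace $U\subset\R^n$ \emph{flat} if $\xi+U\subset V$ for some $\xi\in\Z^n$. For $X\subset V\cap B_N$ put
\[
\Lambda(X)=\max_{U\text{ flat}}\ \max_{\xi\in\Z^n}\ \#\big(X\cap(\xi+U)\big). \tag{0.3}
\]
Assume $D\ge2$ and $N\ge3$. Our main result (Proposition 2) is that for every such $X$
\[
\|f\|_p\le (D\log N)^{C(n,p)}\,\Lambda(X)^{\frac12-\frac1p}\,\|f\|_2,\qquad 2\le p<2+\tfrac4m . \tag{0.4}
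\]
The endpoint holds with an additional factor $N^\varepsilon$. If $V$ contains no line through two lattice points, that factor is not needed, and we obtain (Proposition 3)
\[
\|f\|_{2+\frac4m}\le (D\log N)^{C(n)}\|f\|_2 . \tag{0.5}
\]

Thus (0.2) holds with $p=\frac{2(n+1)}{n-1}$ for the dilates of every compact real algebraic hypersurface. The same is true for the eigenfunctions on $\T^n$ of every elliptic operator with constant coefficients, whether or not the level sets of its symbol are convex. On an arbitrary variety, (0.2) holds with $p=2+\frac4m$ once the lines are deleted.

A second consequence is a periodic Strichartz inequality for every dispersion relation $P\in\Z[\xi_1,\dots,\xi_d]$. Let $r$ be the largest dimension of an affine subspace, spanned by lattice points, on which $P$ is an affine function. Then
\[
\Big\|\sum_{|\xi|\le N}a_\xi e^{2\pi i(x\cdot\xi+tP(\xi))}\Big\|_{L^{2+4/d}(\T^{d+1})}
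\ll_P(\log N)^{C(d)}N^{\frac r{d+2}}\|a\|_{\ell^2}, \tag{0.6}
\]
and the power of $N$ is optimal for each $P$. For quadratic $P$ of any signature, the loss for a given set of frequencies is controlled by the number of them on a single affine null subspace.

The $\ell^2$-decoupling inequality fails when the second fundamental form is indefinite. For indefinite quadratic $P$, the bound in \cite{BD2} has a power loss determined by the real signature, regardless of the set of frequencies. Finer results are known for $m=2$, where the critical exponent is $4$; see \cite{GMO}. The closest predecessor of (0.4) is the theorem of Jing and Wu \cite{JW}. It bounds the additive energy of a finite subset of an algebraic surface in $\R^3$ in terms of its concentration on lines, with no dependence on the height. See also \cite{CDW} for curves and \cite{Hu} for energy bounds on other varieties. For $m\ge3$ the critical exponent lies strictly between $2$ and $4$, so the problem is no longer one of counting. We are not aware of a published bound like (0.5), with any $p>2$, for general line-free varieties in these dimensions.

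The proof does not use decoupling. One ingredient is to replace the equations of $V$ by congruences and to average over the prime modulus. This idea comes from Wei \cite{W}, who was motivated by work of Lewko on the squares. Using Gauss sums, Wei deduces the critical inequality for the paraboloid, with the sharp logarithm, from a subcritical one. Lemma 3 and the arguments of \S3 adapt this method, with Parseval's identity in place of Gauss sums. The main new ingredient is Proposition 1, which replaces the subcritical input. It says that a function with spectrum in $V$ cannot concentrate on a set that is sparse in every coset of every subtorus orthogonal to a flat subspace.

The exponent $2+\frac4m$ is the best one valid for all varieties, but it need not be the best for a given variety. In particular we make no progress on the conjecture, recalled in \cite{B}, that for spheres it can be raised to $\frac{2n}{n-2}$.

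Unless otherwise indicated, $C$ and $c$ denote positive constants depending only on $n$. We write $L=D\log N$. Since $L\ge2$, constants can be absorbed in $L^C$.

\section*{(1). A Multilinear Estimate}

We need an arithmetic counterpart of the multilinear restriction theorem of \cite{BCT}. As in Guth's proof of the multilinear Kakeya inequality \cite{G}, the Loomis--Whitney inequality is applied one scale at a time. Here the scales are subgroups, and nothing is lost.

\begin{lemma}
Let $n\ge2$ and let $\ell$ be a prime. Let $F_1,\dots,F_n\in\Z[\xi_1,\dots,\xi_n]$ and $b_1,\dots,b_n\in\Z^n$ be such that the vectors $v_j=\nabla F_j(b_j)$ are linearly independent modulo $\ell$. Let $h_j$ be a trigonometric polynomial with spectrum in
$\{\xi\equiv b_j \ (\mathrm{mod}\ \ell),\ F_j(\xi)=0\}$. Then, for every probability measure $\nu$ on $\T^n$,
\[
\int_{\T^n}\prod_{j=1}^n\big(|h_j|^2*\nu\big)^{\frac1{n-1}}\le\prod_{j=1}^n\|h_j\|_2^{\frac2{n-1}}. \tag{1.1}
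\]
\end{lemma}

\begin{proof}
For $i\ge1$, let $g_j^{(i)}$ be the average of $|h_j|^2*\nu$ over translations by the group $G_i=\ell^{-i}\Z^n/\Z^n$. Then $g_j^{(1)}=|h_j|^2*\nu$, and $g_j^{(i)}=\|h_j\|_2^2$ for large $i$.

A frequency of $g_j^{(i)}$ has the form $k=\xi'-\xi\in\ell^i\Z^n$, with $\xi,\xi'$ in the spectrum of $h_j$. Since $2i\ge i+1$, Taylor's formula gives
\[
0=F_j(\xi')-F_j(\xi)\equiv k\cdot\nabla F_j(\xi)\equiv k\cdot v_j\pmod{\ell^{i+1}}.
\]
Hence $g_j^{(i)}$ is invariant under translation by $\ell^{-i-1}v_j$. On a coset of $G_{i+1}$ it is therefore a function on $G_{i+1}/G_i\simeq\F_\ell^n$ which, in the basis $v_1,\dots,v_n$, does not depend on the $j$-th coordinate. By the Loomis--Whitney inequality, the average of $\prod_j(g_j^{(i)})^{1/(n-1)}$ over this coset is at most $\prod_j(g_j^{(i+1)})^{1/(n-1)}$. So the integral of the product is nondecreasing in $i$, which proves (1.1).
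\end{proof}

\section*{(2). Lemmas on Congruences and Concentration}

We allow a subvariety to be deleted. Let $V$ be as in \S0, and let $V'$ be the common zero set of a family of polynomials of degree at most $D$ (possibly $V'=\emptyset$). Put
\[
Z=(V\setminus V')\cap\Z^n .
\]
From now on a rational subspace $U$ is called \emph{flat} if $\xi+U\subset V$ for some $\xi\in Z$, and (0.3) is understood accordingly.

The degree of $V$ is the sum of the degrees of its irreducible components. We use three standard facts; see \cite{He} for (a) and (b), and \cite{Ch} for (c).
\begin{itemize}
\item[(a)] $V$ is the common zero set of polynomials of degree at most $D$.
\item[(b)] If $V$ is irreducible and the polynomial $G$ does not vanish identically on $V$, then $V\cap\{G=0\}$ has dimension at most $m-1$ and degree at most $D\deg G$.
\item[(c)] The restrictions to $V$ of the polynomials of degree at most $t$ form a space of dimension at most $D\binom{t+m}{m}$.
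\end{itemize}

\begin{lemma}
Let $Y$ be the common zero set of a family of polynomials of degree at most $D$. The space of polynomials of degree at most $D$ vanishing on $Y\cap B_N$ has a basis $F_1,\dots,F_s$ with integer coefficients of size at most $\exp(L^C)$. The common zeros of the $F_i$ lie in $Y$.
\end{lemma}

\begin{proof}
This space is the kernel of an integer matrix with at most $(D+1)^n$ columns and with entries of size at most $N^D$. Cramer's rule gives the basis. The equations of $Y$ belong to the space, which gives the last assertion.
\end{proof}

Let $\Gamma_Q\subset\T^n$ be the union of the groups $q^{-1}\Z^n/\Z^n$ over $1\le q\le2Q$.

\begin{lemma}
For every $Q\ge1$ there is a complex measure $\kappa_Q$ supported on $\Gamma_Q$ such that $0\le\widehat{\kappa_Q}\le1$,
\[
|\widehat{\kappa_Q}(\xi)-1_Z(\xi)|\le L^CQ^{-1}\quad\text{for }\xi\in B_N, \tag{2.1}
\]
and the total variation satisfies
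\[
\|\kappa_Q\|\le L^CQ^{m/2}. \tag{2.2}
\]
\end{lemma}

\begin{proof}
Let $Y$ be either $V$ or $V\cap V'$. For a prime $q$, let $Y_q\subset\F_q^n$ be the reduction of $Y\cap B_N$. Choose one point of $Y\cap B_N$ above each element of $Y_q$. Every function on $\F_q^n$ is a polynomial of degree at most $nq$. The chosen points therefore impose independent conditions on polynomials of that degree modulo $q$, hence also over $\C$. By (c), $\#Y_q\le CDq^m$.

Let $\kappa_{Y,q}$ be the measure on $q^{-1}\Z^n/\Z^n$ with Fourier transform $1_{Y_q}(\xi\bmod q)$. By Cauchy--Schwarz and Parseval,
\[
\|\kappa_{Y,q}\|\le(\#Y_q)^{1/2}\le CD^{1/2}q^{m/2}.
\]
Define $\kappa_Q$ as the average of $\kappa_{V,q}-\kappa_{V\cap V',q}$ over the primes $Q<q\le2Q$. Only (2.1) remains to be checked.

If $Q\ge2N$, reduction modulo $q$ is injective on $B_N$ and the left side of (2.1) vanishes. Otherwise the average involves at least $cQ/\log N$ primes. For $\xi\in Y\cap B_N$ we have $\widehat{\kappa_{Y,q}}(\xi)=1$ for all $q$. For $\xi\in B_N\setminus Y$, one of the polynomials of Lemma 2 has $F_i(\xi)\ne0$, and $\widehat{\kappa_{Y,q}}(\xi)=0$ unless $q$ divides $F_i(\xi)$. This happens for at most $L^C$ primes, and (2.1) follows.
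\end{proof}

In the next two lemmas, $F_1,\dots,F_s$ are the polynomials given by Lemma 2 for $Y=V$. For $k\in\Z^n\setminus\{0\}$ put
\[
V_k=\{\xi\in V:\ k\cdot\nabla F_i(\xi)=0\ \text{ for all } i\}.
\]
Given a prime $\ell$ and $b\in\F_\ell^n$, let $\nn(b)\subset\F_\ell^n$ be the span of the vectors $\nabla F_i(b)$. Let $h_b$ be the part of a trigonometric polynomial $h$ with frequencies congruent to $b$. For a subspace $W\subset\F_\ell^n$, write
\[
h^W=\sum_{b:\ \nn(b)\subset W}h_b .
\]
The following lemma is in the spirit of Gallagher's larger sieve \cite{Ga}.

\begin{lemma}
Let $K\ge L^C$, with $C$ large enough. Suppose that $h$ has spectrum in $V\cap B_N$, that $\|h\|_2\le1$, and that
\[
\sum_{\xi\in V_k}|\widehat h(\xi)|^2\le K^{-5n}\quad\text{for all }k\in\Z^n\setminus\{0\}. \tag{2.3}
\]
Then there is a prime $\ell\le2K^{6n}$ such that $\|h^W\|_2^2\le K^{-4}$ for every proper subspace $W$ of $\F_\ell^n$.
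\end{lemma}

\begin{proof}
Let $\mu=|\widehat h|^2$, and give the tuples $(\xi_1,\dots,\xi_n)$ the measure $\mu^{\otimes n}$. Suppose that the vectors $\nabla F_i(\xi_j)$, taken over all $i$ and $j$, do not span $\Q^n$. Then, for some $j$, all the gradients at $\xi_j$ lie in the proper subspace spanned by the gradients at $\xi_1,\dots,\xi_{j-1}$. So $\xi_j\in V_k$ for a vector $k$ determined by the earlier points. By (2.3), such tuples have measure at most $nK^{-5n}$.

For any other tuple, some $n$ of the gradients have a nonzero integer determinant, of size at most $\exp(L^C)$. They span $\F_\ell^n$ for all but $L^C$ primes $\ell$. Averaging over the primes in $(K^{6n},2K^{6n}]$, we find one for which the tuples whose gradients do not span $\F_\ell^n$ have measure at most
\[
nK^{-5n}+L^CK^{-6n}\log K\le K^{-4n}.
\]
If $W$ is proper, every tuple from the spectrum of $h^W$ is of this kind. Hence $\|h^W\|_2^{2n}\le K^{-4n}$.
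\end{proof}

Fix a Schwartz function $\psi$ on $\R^n$ with $1_{[-1,1]^n}\le\widehat\psi\le1_{[-2,2]^n}$. Let $\phi_M$ be the periodization of $M^n\psi(Mx)$, so that $\widehat{\phi_M}(\xi)=\widehat\psi(\xi/M)$. Let $I_\delta$ be the image of $[-\delta,\delta]^n$ in $\T^n$. For $M,R\ge1$ we have
\[
\int_{\T^n\setminus I_{R/M}}|\phi_M|\le\frac CR,\qquad
\int_{\T^n}\sup_{y\in I_{R/M}}|\phi_M(x+y)|\,dx\le CR^n. \tag{2.4}
\]

The next lemma is the main step. It turns concentration on a small set into almost equally strong concentration on smaller sets. We use the broad--narrow dichotomy of \cite{BG}, but in order to cut $h$ in physical space. Lemma 3 then brings the spectrum of each piece back into $Z$.

\begin{lemma}
Let $n\ge2$. Let $K$ and $h$ be as in Lemma 4, and suppose that $h$ has spectrum in $Z\cap B_M$, where $1\le M\le N/2$. Let $E$ be a Borel set with $|E|\le K^{-t}$, where $t\ge t_*(n)$. Then there are finitely many Borel sets $E_W\subset E$ and functions $g_W$ with spectrum in $Z\cap B_{2M}$ such that
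\[
|E_W|\le K^{-t-1},\qquad\sum_W\|g_W\|_2^2\le1, \tag{2.5}
\]
and
\[
\|h\|_{L^2(E)}\le\Big(1+\frac Ct\Big)\Big(\sum_W\|g_W\|_{L^2(E_W)}^2\Big)^{1/2}+\frac CK. \tag{2.6}
\]
\end{lemma}

\begin{proof}
Take $\ell$ from Lemma 4 and put $\alpha=K^{t/2-1}$. The part of $E$ where $|h|<\alpha$ contributes at most $1/K$ to $\|h\|_{L^2(E)}$. We may therefore assume $|h|\ge\alpha$ on $E$.

Let $\NN=\Gamma_{K^2}+I_{K/M}$. This is a compact symmetric set containing $0$. Write $\NN^j$ for its $j$-fold sumset, with $\NN^0=\{0\}$. Let $J\ge4n$ be an integer, to be chosen below. For $0\le j\le J+1$ and $x\in\T^n$, define
\[
W_j(x)=\operatorname{span}\Big\{\nn(b):\ \max_{x+\NN^j}|h_b|\ge\frac{\alpha}{2\ell^n}\Big\}\subset\F_\ell^n .
\]
Then
\[
W_{j-1}(x)\subset W_j(x+y)\subset W_{j+1}(x)\qquad(y\in\NN,\ 1\le j\le J). \tag{2.7}
\]
The chain $W_0(x)\subset\dots\subset W_{J+1}(x)$ has at most $n$ strict inclusions. Hence $W_{j-1}(x)=W_{j+1}(x)$ for at least $J-2n$ values of $j$. By averaging, we can fix $j$ such that the disjoint sets
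\[
E_W=\{x\in E:\ W_{j-1}(x)=W_{j+1}(x)=W\},
\]
indexed by the subspaces of $\F_\ell^n$, satisfy
\[
\int_E|h|^2\le\frac J{J-2n}\sum_W\int_{E_W}|h|^2. \tag{2.8}
\]
The sets $\Omega_W=\{x\in\T^n:W_j(x)=W\}$ are also disjoint, and (2.7) gives
\[
E_W+\NN\subset\Omega_W. \tag{2.9}
\]

We first estimate $|E_W|$ when $W$ is proper. If $x\in E_W$ and $\nn(b)\not\subset W$, then $|h_b(x)|<\alpha/(2\ell^n)$. So $|h^W|\ge\alpha/2$ on $E_W$, and Lemma 4 gives
\[
|E_W|\le4\alpha^{-2}K^{-4}\le K^{-t-1}.
\]

Next let $W=\F_\ell^n$. Put $\phi^*(x)=\max_{x+\NN^{J+1}}|\phi_M|$. Since $\#\Gamma_{K^2}\le K^C$, (2.4) gives $\|\phi^*\|_1\le K^{CJ}$. Let $\nu$ be the probability measure with density $\phi^*/\|\phi^*\|_1$. From $h_b=h_b*\phi_M$ and Cauchy--Schwarz we get
\[
\max_{x+\NN^{J+1}}|h_b|^2\le K^{CJ}\,(|h_b|^2*\nu)(x).
\]
Consequently, for each $x\in E_W$ there are classes $b_1,\dots,b_n$, not necessarily distinct, and indices $i_1,\dots,i_n$, such that the vectors $\nabla F_{i_u}(b_u)$ form a basis of $\F_\ell^n$ and
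\[
(|h_{b_u}|^2*\nu)(x)\ge K^{t-CJ}\qquad(1\le u\le n).
\]
Apply Lemma 1 and Chebyshev's inequality to each of the at most $\ell^{n^2}$ possible tuples of classes. We obtain
\[
|E_W|\le\ell^{n^2}K^{-(t-CJ)\frac n{n-1}}\le K^{-t-\frac t{n-1}+C_1J},
\]
with $C_1=C_1(n)$. Now choose $J=\lfloor t/(2nC_1)\rfloor$. If $t_*$ is large enough, then $J\ge4n$ and $|E_W|\le K^{-t-1}$.

It remains to construct $g_W$. Let $\Pi$ be the Fourier multiplier with symbol $1_Z\widehat{\phi_M}$, and put $g_W=\Pi(h1_{\Omega_W})$. These functions have spectrum in $Z\cap B_{2M}$. They satisfy (2.5) because the $\Omega_W$ are disjoint.

Let $A$ be convolution with $\kappa_{K^2}*(\phi_M1_{I_{K/M}})$. By Lemma 3 and (2.4), $\|A-\Pi\|_{2\to2}\le C/K$. The kernel of $A$ is supported in $\NN$, so (2.9) shows that $Ah=A(h1_{\Omega_W})$ on $E_W$. As $\Pi h=h$, on $E_W$ we have
\[
h=g_W+(A-\Pi)(h1_{\Omega_W})+(\Pi-A)h .
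\]
Using the disjointness of the $\Omega_W$ for the second term and that of the $E_W$ for the third, we find
\[
\Big(\sum_W\|h\|_{L^2(E_W)}^2\Big)^{1/2}\le\Big(\sum_W\|g_W\|_{L^2(E_W)}^2\Big)^{1/2}+\frac CK .
\]
Together with (2.8) and the choice of $J$, this proves (2.6).
\end{proof}

For a rational subspace $U$, let $T_U$ be the image of $U^\perp$ in $\T^n$. It is a subtorus, and we write $\E_Ug(x)$ for the average of $g$ over $x+T_U$. Call a Borel set $E\subset\T^n$ \emph{$\beta$-thin} if
\[
\E_U1_E(x)\le\beta\quad\text{for all }x\in\T^n\text{ and all flat }U. \tag{2.10}
\]
An iteration of Lemma 5 leads to the following statement.

\begin{proposition}
Let $0<\beta\le1$. If $E$ is $\beta$-thin and $h$ has spectrum in $Z\cap B_N$, then
\[
\|h\|_{L^2(E)}\le L^C\beta^c\|h\|_2. \tag{2.11}
\]
\end{proposition}

\begin{proof}
We argue by induction on $m\ge0$, for all ambient dimensions up to $n$. Thinness is preserved when $V$ is replaced by an algebraic subset. Splitting $h$ into at most $D$ parts, we may thus assume that $V$ is irreducible of dimension $m$. We may also assume $Z\neq\emptyset$. Then $\{0\}$ is flat, so $|E|\le\beta$. This settles the case $m=0$.

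Let $m\ge1$, and suppose (2.11) holds in smaller dimensions with exponent $c'$. We may assume $\beta<1$ and $E\ne\emptyset$. Then $\R^n$ is not flat, so $V\ne\C^n$ and $n\ge2$. Fix an integer $t_0\ge\max(t_*,5,(3n+2)/c')$, and put
\[
t_1=t_0+\lceil\log_2N\rceil,\qquad N_0=2^{t_1}N,\qquad K=\beta^{-1/t_0}.
\]
We use Lemmas 2--5 with $N_0$ in place of $N$; note that $D\log N_0\le L^C$. In particular, $F_1,\dots,F_s$ is now a basis of the polynomials of degree at most $D$ vanishing on $V\cap B_{N_0}$.

If some $F_i$ does not vanish identically on $V$, apply the induction hypothesis to $V\cap\{F_i=0\}$, using (b). So we may assume that $V$ is exactly the common zero set of the $F_i$. There are two cases.

\medskip
\noindent\emph{Case 1. The vectors $\nabla F_i(\xi)$, $\xi\in V\cap B_{N_0}$, do not span $\Q^n$.}

By Cramer's rule they are all orthogonal to a primitive $k\in\Z^n$ with $|k|\le\exp(L^C)$. Each polynomial $k\cdot\nabla F_i$ vanishes on $V\cap B_{N_0}$, so it lies in the span of the $F_j$. Hence all derivatives of $F_i$ in the direction $k$ vanish on $V$, and $V+\C k=V$.

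Let $\pi$ be a matrix whose rows form a reduced basis of the lattice $k^\perp\cap\Z^n$. Its entries are at most $C|k|$ in size, and it maps $\Z^n$ onto $\Z^{n-1}$ with kernel $\Z k$. We have $V=\pi^{-1}(\widetilde V)$, where $\widetilde V\subset\C^{n-1}$ has dimension $m-1$ and degree at most $D$. The set $\widetilde V'=\{\zeta:\pi^{-1}(\zeta)\subset V'\}$ is defined by polynomials of degree at most $D$. A line not contained in $V'$ meets it in finitely many points, so
\[
\pi(Z)=(\widetilde V\setminus\widetilde V')\cap\Z^{n-1}.
\]
It follows that if $\widetilde U$ is flat for $(\widetilde V,\widetilde V')$, then $U=\pi^{-1}(\widetilde U)$ is flat for $(V,V')$. The transpose $\pi^*$ maps $T_{\widetilde U}$ onto $T_U$.

For every $x\in\T^n$, the set $\{y\in\T^{n-1}:x+\pi^*y\in E\}$ is therefore $\beta$-thin for $(\widetilde V,\widetilde V')$. The function $y\mapsto h(x+\pi^*y)$ has spectrum in $\pi(Z)$, with frequencies of size at most $\exp(L^C)$. Apply the induction hypothesis to it, square, and integrate in $x$. This gives (2.11).

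\medskip
\noindent\emph{Case 2. These vectors span $\Q^n$.}

For every $k\ne0$, some $k\cdot\nabla F_i$ does not vanish identically on $V$. By (b) and the induction hypothesis,
\[
\|g\|_{L^2(E)}\le L^C\beta^{c'}\|g\|_2\le L^CK^{-3n-2}\|g\|_2 \tag{2.12}
\]
whenever $g$ has spectrum in $Z\cap V_k\cap B_{N_0}$. We shall prove (2.11) with $c=1/t_0$. For this we may assume that $K$ exceeds any fixed power of $L$, since otherwise (2.11) is trivial.

For integers $t_0\le t\le t_1$, let $\eta_t$ be the supremum of $\|g\|_{L^2(E')}$ over all Borel sets $E'\subset E$ with $|E'|\le K^{-t}$ and all $g$ with spectrum in $Z\cap B_{2^tN}$ and $\|g\|_2\le1$. We claim that
\[
\eta_t\le\Big(1+\frac Ct\Big)\eta_{t+1}+\frac CK\qquad(t_0\le t<t_1). \tag{2.13}
\]
Take such $E'$ and $g$. As long as the remaining coefficients of $g$ violate (2.3) for some $k$, remove all the frequencies in that $V_k$. There are at most $K^{5n}$ removals. By (2.12) and Cauchy--Schwarz, the sum of the removed parts has $L^2(E)$-norm at most
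\[
L^CK^{5n/2}K^{-3n-2}\le1/K.
\]
Apply Lemma 5 to the remainder and the set $E'$, with $M=2^tN$. By (2.5) we have $\|g_W\|_{L^2(E_W)}\le\eta_{t+1}\|g_W\|_2$, and (2.13) follows.

At the last step, Cauchy--Schwarz gives
\[
\eta_{t_1}^2\le K^{-t_1}\,\#B_{N_0}\le K^{-t_1}2^{(2t_1+2)n}\le K^{-2},
\]
because $K\ge2^{4n}$ and $t_1\ge5$. Since $\prod_{t_0\le t<t_1}(1+C/t)\le t_1^C$, iteration of (2.13) yields
\[
\eta_{t_0}\le t_1^C/K\le L^C\beta^{1/t_0}.
\]
As $|E|\le\beta=K^{-t_0}$, this proves (2.11).
\end{proof}

\section*{(3). Moment Inequalities and Applications}

We keep the notation of \S2, with $m\ge1$. Level sets are thin for the following reason. If $f$ is given by (0.1) and $U$ is flat, then orthogonality on $T_U$ and Cauchy--Schwarz give
\[
\E_U|f|^2(x)=\sum_{H}\Big|\sum_{\xi\in X\cap H}a_\xi e^{2\pi ix\cdot\xi}\Big|^2\le\Lambda(X)\|f\|_2^2, \tag{3.1}
\]
where $H$ runs over the translates of $U$.

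\begin{proposition}
Let $X\subset Z\cap B_N$ and let $f$ have spectrum in $X$. For $2\le p<2+\frac4m$,
\[
\|f\|_p\le L^{C(n,p)}\Lambda(X)^{\frac12-\frac1p}\|f\|_2. \tag{3.2}
\]
Moreover, for every $\varepsilon>0$,
\[
\|f\|_{2+\frac4m}\le L^{C(n,\varepsilon)}N^\varepsilon\Lambda(X)^{\frac1{m+2}}\|f\|_2. \tag{3.3}
\]
\end{proposition}

\begin{proof}
Normalize $\|f\|_2=1$ and write $\Lambda=\Lambda(X)$. For $\alpha>0$, put
\[
E=\{|f|>\alpha\},\qquad g=\phi_N*\Big(\frac f{|f|}1_E\Big),\qquad \widehat h=1_Z\,\widehat g .
\]
Then $\|g\|_1\le C|E|$ and $\|g\|_2\le|E|^{1/2}$. Since $1_Z\widehat{\phi_N}=1$ on $X$,
\[
\alpha|E|\le\int_E|f|=\langle f,h\rangle. \tag{3.4}
\]
Lemma 3, with $2N$ in place of $N$, gives for all $Q\ge1$
\[
\|\kappa_Q*g-h\|_2\le L^CQ^{-1}|E|^{1/2},\qquad\|\kappa_Q*g\|_1\le L^CQ^{m/2}|E|. \tag{3.5}
\]

Suppose $\alpha^2\ge\Lambda$. By (3.1), $E$ is $\beta$-thin with $\beta=\Lambda/\alpha^2$. Proposition 1 applied to $\phi_N*h$ gives
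\[
\|h\|_2^2=\langle h,g\rangle\le|E|^{1/2}\|\phi_N*h\|_{L^2(E)}\le L^C\beta^c|E|^{1/2}\|h\|_2. \tag{3.6}
\]
Put $Q_i=2^i\beta^{-c}$ and $g_i=\kappa_{Q_i}*g$ for $i\ge0$, and put $g_{-1}=0$. Then $h=\sum_{i\ge0}(g_i-g_{i-1})$. By (3.5), and by (3.6) when $i=0$,
\[
\|g_i-g_{i-1}\|_2\le L^CQ_i^{-1}|E|^{1/2},\qquad\|g_i-g_{i-1}\|_1\le L^CQ_i^{m/2}|E| .
\]
H\"older's inequality $\|\cdot\|_{p'}\le\|\cdot\|_1^{1-2/p}\|\cdot\|_2^{2/p}$ now shows that
\[
\|h\|_{p'}\le L^C|E|^{1/p'}\sum_{i\ge0}Q_i^{-\sigma},\qquad\sigma=\frac{m+2}p-\frac m2 .
\]
The hypothesis on $p$ means exactly that $\sigma>0$. Inserting this bound in (3.4), we obtain
\[
\alpha\,\big|\{|f|>\alpha\}\big|^{1/p}\le L^{C(n,p)}\Big(\frac\Lambda{\alpha^2}\Big)^{c\sigma}\|f\|_p\qquad(\alpha^2\ge\Lambda). \tag{3.7}
\]
Take $\alpha_0^2=L^{C_2}\Lambda$, with $C_2=C_2(n,p)$ large. Summing (3.7) over the levels $2^i\alpha_0$ gives
\[
\|f\|_p^p\le\alpha_0^{p-2}+\sum_{i\ge0}(2^{i+1}\alpha_0)^p\,\big|\{|f|>2^i\alpha_0\}\big|\le\alpha_0^{p-2}+\tfrac12\|f\|_p^p .
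\]
This proves (3.2). To get (3.3), take $p$ close to $2+\frac4m$ and use $\|f\|_\infty\le(3N)^{n/2}$.
\end{proof}

The factor $N^\varepsilon$ can be removed if we count all the lattice points on the flat subspaces.

\begin{proposition}
Let $\mathcal B=\prod_i[-N_i,N_i]$ with $1\le N_i\le N$, and put
\[
\Lambda_0=\max_{U\ \mathrm{flat}}\#(U\cap\Z^n\cap\mathcal B).
\]
If $f$ has spectrum in $Z\cap\mathcal B$, then
\[
\|f\|_{2+\frac4m}\le L^C\Lambda_0^{\frac1{m+2}}\|f\|_2. \tag{3.8}
\]
\end{proposition}

\begin{proof}
Let $\|f\|_2=1$. Define $E,g,h$ as above, replacing $\phi_N$ by the kernel with Fourier transform $\widehat\psi(\xi_1/N_1,\dots,\xi_n/N_n)$. Then (3.4) and (3.5) still hold, and $h$ has spectrum in $Z\cap2\mathcal B$. We may assume $|E|>0$, so that $h\neq0$.

The box $2\mathcal B$ is covered by $4^n$ translates of $\frac12\mathcal B$. A translate of a flat subspace therefore contains at most $4^n\Lambda_0$ of its lattice points. By (3.1), the set $\{|h|>\tau\|h\|_2\}$ is $4^n\Lambda_0\tau^{-2}$-thin. By Proposition 1, it carries at most half of $\|h\|_2^2$ for a suitable $\tau=L^C\Lambda_0^{1/2}$. Integrating $|h|^2$ over the complement, we get
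\[
\tfrac12\|h\|_2^2\le\tau\|h\|_2\,\|\kappa_Q*g\|_1+\|h\|_2\,\|h-\kappa_Q*g\|_2 .
\]
Thus, by (3.5),
\[
\|h\|_2\le L^C\big(\Lambda_0^{1/2}Q^{m/2}|E|+Q^{-1}|E|^{1/2}\big).
\]
If $\Lambda_0|E|\le1$, the choice $Q=(\Lambda_0|E|)^{-1/(m+2)}$ and (3.4) give
\[
\alpha|E|\le\|h\|_2\le L^C|E|^{1/2}(\Lambda_0|E|)^{\frac1{m+2}}.
\]
If $\Lambda_0|E|>1$, the same bound follows from $\|h\|_2\le|E|^{1/2}$. With $p=2+\frac4m$, it reads $\alpha|E|^{1/p}\le L^C\Lambda_0^{1/(m+2)}$. Summing over the $O(\log N)$ dyadic levels $1\le\alpha\le(3N)^{n/2}$ proves (3.8).
\end{proof}

If $V$ contains no line through two lattice points, then $\Lambda_0=1$ and we obtain (0.5).

\begin{corollary}
Let $n\ge2$ and $p=\frac{2(n+1)}{n-1}$.

\textup{(i)} Let $S\subset\R^n$ be the real zero set of a polynomial $F$ of degree at most $D$. Suppose that $S$ contains no line, as is the case when $S$ is compact. For every $T\in GL_n(\R)$ and every $f$ with spectrum in $T(S)\cap B_N$, we have $\|f\|_p\le L^C\|f\|_2$.

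\textup{(ii)} Let $\mathcal P$ be an elliptic differential operator of positive order with constant coefficients on $\T^n$. If $\mathcal P\varphi=\lambda\varphi$, then
\[
\|\varphi\|_p\ll_{\mathcal P}\big(\log(3+|\lambda|)\big)^C\|\varphi\|_2 .
\]
\end{corollary}

\begin{proof}
For (i), apply (0.5) to the complex zero set of $F\circ T^{-1}$. For (ii), apply it to the set where the symbol of $\mathcal P$ equals $\lambda$. By ellipticity, the real points of that set have size $O_{\mathcal P}(1+|\lambda|)$.
\end{proof}

\begin{corollary}
Let $V$ be any algebraic set of dimension $m$. If the frequencies of $f$ belong to $V\cap B_N$ and lie on no complex line contained in $V$, then
\[
\|f\|_{2+\frac4m}\ll_V(\log N)^C\|f\|_2 .
\]
\end{corollary}

\begin{proof}
The pairs $(\xi,[v])\in V\times\mathbb P^{n-1}$ with $\xi+\C v\subset V$ form a Zariski closed set. Its projection $V'$ to $V$ is Zariski closed as well. For this $V'$, no subspace other than $\{0\}$ is flat. Increase $D$ if necessary and apply Proposition 3.
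\end{proof}

We turn to dispersive equations. For $P\in\Z[\xi_1,\dots,\xi_d]$ and $A\subset\Z^d\cap[-N,N]^d$, write
\[
u(x,t)=\sum_{\xi\in A}a_\xi e^{2\pi i(x\cdot\xi+tP(\xi))}.
\]

\begin{corollary}
Let $r$ be as in \textup{(0.6)}. Then
\[
\|u\|_{L^{2+4/d}(\T^{d+1})}\ll_P(\log N)^{C(d)}N^{\frac r{d+2}}\|a\|_{\ell^2}, \tag{3.9}
\]
and the exponent $\frac r{d+2}$ cannot be lowered.
\end{corollary}

\begin{proof}
Apply Proposition 3 to the graph of $P$ and the box
\[
[-N,N]^d\times[-C_PN^{\deg P},\,C_PN^{\deg P}].
\]
A flat subspace projects injectively to $\R^d$ and has dimension at most $r$. Hence $\Lambda_0\le(2N+1)^r$.

Conversely, suppose that $P$ is affine on $\xi_0+\sum_{i\le r}\R v_i$, where $\xi_0,v_i\in\Z^d$ and the $v_i$ are independent. Take $a_\xi=1$ at the points $\xi_0+\sum k_iv_i$ with integers $0\le k_i\le c_PN$. Then $|u|$ is the modulus of a product of $r$ Dirichlet kernels in independent variables, so $\|u\|_{2+4/d}\gg_P N^{r/(d+2)}\|a\|_{\ell^2}$.
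\end{proof}

We have $r=0$ whenever $\deg P\ge2$ and the leading form of $P$ has no nontrivial rational zero. An example is
\[
P=\xi_1^k+2\xi_2^k+\dots+2^{d-1}\xi_d^k,\qquad k\ge\max(d,3),
\]
as one sees from the $2$-adic valuations of the terms. For odd $k$, its Hessian takes every signature.

\begin{corollary}
Let $P$ be an integral quadratic form. Suppose that $A$ has at most $\Lambda$ points on any translate of a subspace on which $P$ vanishes identically. Then
\[
\|u\|_{L^{2+4/d}(\T^{d+1})}\ll_{d,\varepsilon}N^\varepsilon\Lambda^{\frac1{d+2}}\|a\|_{\ell^2}. \tag{3.10}
\]
\end{corollary}

\begin{proof}
A flat subspace for the graph of $P$ projects to a subspace on which $P$ vanishes. So the graph $X$ of $P$ over $A$ has $\Lambda(X)\le\Lambda$, and (3.3) applies.
\end{proof}

\noindent\textbf{Remark.}
The paraboloid contains no rational line. It shows that the exponent $2+\frac4m$ cannot be raised, and that some power of $\log N$ is needed in (0.5); see \cite{B1}.

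In (0.3) we count points on all translates of a flat subspace, including those not contained in $V$. For a quadric this makes no difference, since its equation is affine on each such translate. If all flat subspaces have dimension at most one, it changes $\Lambda(X)$ by a factor of at most $D$. We do not know whether, for general $V$ and $X$, it is enough in (3.2) to count points on the affine subspaces contained in $V$.

\end{document}
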